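# Algebraic stacks are determined by their tensor triangulated derived categories

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

A *stack* means a noetherian algebraic stack with quasi-affine diagonal. Examples are noetherian schemes and algebraic spaces, noetherian Deligne–Mumford stacks with separated diagonal, and quotients of varieties by affine algebraic groups.

Write $D(X)$ for the unbounded derived category of complexes with quasi-coherent cohomology, and $\operatorname{Perf}(X)$ for the perfect complexes. A *tt-equivalence* is an exact symmetric monoidal equivalence whose monoidal constraint is compatible with the shift. No enhancement or t-structure is part of the data.

Balmer proved that a noetherian scheme is determined by its tensor triangulated category of perfect complexes [Bal]. The reconstruction problem for stacks, taken up in [FI], asks whether the tensor triangulated derived category also determines a stack. There are two obstacles.

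- The Balmer spectrum of a tame stack sees only the coarse space [Ha].
- Tannaka duality needs the t-structure, which is not intrinsic. On $B\mathbb G_m$, the shear $\mathcal O(n)\mapsto\mathcal O(n)[2n]$ is a tt-equivalence.

### Previous results

*With the t-structure or its heart given*, reconstruction is known in great generality, by Lurie [Lu], Bhatt–Halpern-Leistner [BHL], Hall–Rydh [HR2] and Stefanich [St].

*Without the t-structure, but with a symmetric monoidal ∞-enhancement*, it is known for algebraic spaces [Bh] and for classes of tame separated Deligne–Mumford stacks ([FI]; see also [BHL]). Iwanari [Iw] studies the non-geometric functors that appear for Artin stacks. In a different direction, Ito–Olander [IO] prove Bondal–Orlov reconstruction for certain regular tame stacks.

*For tensor categories*, reconstruction from the monoidal bounded derived category is known in three situations: finitely many simple objects (Xu–Zheng, see [Yu]), semisimplicity (Tan [Ta]), and Yu's conditions on blocks [Yu]. These cover $BG$ for special groups $G$.

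### New results

**Theorem A.** *If $F:D(X)\to D(Y)$ is a tt-equivalence, then $X\cong Y$. More precisely, there are triangulated subcategories $D_w\subset D(X)$, for $w\in\mathbb Z$, stable under truncation, such that:*

1. *Every object is a sum $\bigoplus_wM_w$ with $M_w\in D_w$, and $\operatorname{Hom}(D_v,D_w)=0$ for $v\ne w$.*
2. *$\mathcal O_X\in D_0$ and $D_v\otimes^L D_w\subset D_{v+w}$.*
3. *The functor $F[w]$ is t-exact on $D_w$.*
4. *There is an isomorphism $f:Y\to X$ with $F(M)\cong f^*M[-w]$, naturally for sheaves $M\in D_w$.*

*If no stabilizer of $X$ contains $\mathbb G_m$, then $F$ is t-exact.*

There is no hypothesis on characteristic, tameness, dimension of stabilizers or compact generation.

For perfect complexes the answer depends on the prime $2$. A stack has the *resolution property* if every coherent sheaf is a quotient of a vector bundle.

**Theorem B.** *Let $X,Y$ be connected stacks with the resolution property, and suppose $\operatorname{Perf}(X)$ and $\operatorname{Perf}(Y)$ are tt-equivalent. Then $X\cong Y$ in each of these cases:*

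- *(a) $2$ is not nilpotent on $X$;*
- *(b) no stabilizer of $X$ or $Y$ contains $\mathbb G_m$;*
- *(c) $X$ and $Y$ are classifying stacks of affine group schemes of finite type over fields.*

In particular, every affine group scheme $G$ of finite type over an algebraically closed field $k$ is determined by the $k$-linear tensor triangulated category $D^b(\operatorname{Rep}G)$.

**Theorem C.** *Over a field of characteristic $2$, the non-isomorphic smooth stacks $[\mathbb A^1/\mathbb G_m]$ and $B(\alpha_2\rtimes\mathbb G_m)$ have tt-equivalent categories of perfect complexes.*

Thus the literal extension of Balmer's theorem to stacks is false. To my knowledge, Theorems A and B are new even for quotient stacks over $\mathbb C$, and even for enhanced equivalences. I do not treat non-noetherian stacks, or $\operatorname{Perf}$ without the resolution property.

### Method

The strategy comes from Yu's *simple-shifted equivalences* [Yu]. One does not try to prove t-exactness. Instead, one uses the multiplicativity of extreme cohomology under tensor products to show that each simple object goes to a shifted simple object. The shifts form a grading, and undoing them gives a tensor equivalence of hearts.

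Sheaves on a stack are not built from simple objects, and their tensor product is not exact. We therefore replace simple objects by injective hulls of points, and apply multiplicativity on fibres.

## 2. Standard facts

"Sheaf" means quasi-coherent sheaf, and "injective" means injective in $\operatorname{QCoh}$. Every sheaf is the union of its coherent subsheaves. Cohomology sheaves commute with coproducts, hence with sequential homotopy colimits. We also use the following.

**(S1)** Every morphism from the spectrum of a field to $X$ is affine [HR2, §4]. For a representable morphism $g$ of stacks, $Rg_*$ preserves coproducts and satisfies the projection formula [HR1, §§2, 4].

**(S2)** The functor $D^+(\operatorname{QCoh}X)\to D^+(X)$ is an equivalence, and $M\cong\operatorname{holim}_n\tau_{\ge-n}M$ for all $M\in D(X)$ [HNR, Appendices B, C].

**(S3)** An object of $D(X)$ vanishes if all its derived fibres vanish. This is [Ne, Lemma 2.12], applied on a smooth cover.

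**(S4)** For a noetherian algebraic stack $S$, pullback identifies $\operatorname{Hom}(S,X)$ with the groupoid of right exact symmetric monoidal functors $\operatorname{Coh}X\to\operatorname{Coh}S$ [HR2, Theorem 8.4].

By (S2) and truncation, for an injective sheaf $J$ and any $M\in D(X)$,
$$\operatorname{Hom}(M,J[-n])=\operatorname{Hom}(H^nM,J).\tag{1}$$
Hence a product of injective sheaves is also their product in $D(X)$. Moreover, for any sheaves $M_n$,
$$\bigoplus_nM_n[-n]\ \cong\ \prod_nM_n[-n].\tag{2}$$
For the terms with $n<0$ this follows from (S2). For the rest, use that $D^{\ge m}$ is closed under sums and products.

Finally, in characteristic $2$ and for $d\ne0$, let $G_d=\alpha_2\rtimes\mathbb G_m$ be the group whose representations are graded vector spaces with a square-zero operator of degree $d$. The operator acts on tensor products by the Leibniz rule.

## 3. Comparing fibres

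In §§3–6 we identify $D(X)$ and $D(Y)$ using $F$. This gives one tensor triangulated category with two t-structures, whose cohomology functors are $H_X^n$ and $H_Y^n$. Every statement has a counterpart with $X$ and $Y$ exchanged.

Let $\xi\in|X|$, let $Z$ be its reduced closure, and let $\mathcal I$ be the ideal of $Z$. Localize a smooth affine cover of $X$ at a generic point of the preimage of $Z$. This gives a noetherian local ring $(A,\mathfrak m,\kappa)$ and a flat map
$$\rho:\operatorname{Spec}A\to X,\qquad \mathcal IA=\mathfrak m,$$
taking the closed point to $\xi$. By (S1), $\rho_*$ is exact on modules killed by a power of $\mathfrak m$.

We represent $\xi$ by maps $x:\operatorname{Spec}L\to\operatorname{Spec}\kappa\to X$, with $L$ a field. Let $\omega_x^a(M)$ be the $a$-th cohomology of the derived fibre of $M$. Put $\omega_x=\bigoplus_a\omega_x^a$ and $K_x=x_*L$. Then $\omega_x$ is monoidal, $K_x$ is a sheaf, and
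$$\operatorname{Hom}(M,K_x[-a])=\omega_x^a(M)^\vee .$$

**Lemma 1.** *For each $\xi\in|X|$ there are a field $L$, a representative $x\in X(L)$, a point $y\in Y(L)$, and a natural $L$-linear monoidal isomorphism $\omega_x\cong\omega_y$ of ungraded functors. It preserves the parity of degrees if $\operatorname{char}L\ne2$.*

*Proof.* Choose a representative $x_1\in X(k)$. By (S3) there is $y_1\in Y(k')$, of the form above, with $\omega_{y_1}(K_{x_1})\ne0$. Since $K_{x_1}$ and $K_{y_1}$ are commutative ring objects, the functor
$$h(M)=\bigoplus_n\operatorname{Hom}\bigl(\mathcal O,\ M\otimes^LK_{x_1}\otimes^LK_{y_1}[n]\bigr)$$
is lax symmetric monoidal. The graded-commutative ring $R=h(\mathcal O)=\omega_{y_1}(K_{x_1})$ is nonzero and contains $k$ and $k'$. The projection and Künneth formulas give multiplicative isomorphisms
$$\omega_{x_1}(M)\otimes_kR\ \cong\ h(M)\ \cong\ \omega_{y_1}(M)\otimes_{k'}R .$$

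In characteristic $2$ the ring $R$ is commutative, so it has an ungraded homomorphism to a field $L$. Otherwise its odd elements generate a nil ideal, so it has a homomorphism to a field $L$ killing them. Extend scalars along $R\to L$. ∎

Call such a pair $(x,y)$ *matched*, and fix one until the end of §5.

**Lemma 2.** *There is a monoidal functor $\Omega=\bigoplus_{a,b}\Omega^{a,b}$ to bigraded vector spaces with natural multiplicative isomorphisms*
$$\omega_x^a\cong\bigoplus_b\Omega^{a,b},\qquad \omega_y^b\cong\bigoplus_a\Omega^{a,b}.$$
*If $\operatorname{char}L\ne2$, then $\Omega^{a,b}=0$ when $b-a$ is odd.*

*Proof.* Identify $\omega_x=\omega_y=\omega$. We first show that
$$\omega_x^{\ge a}(M)=\bigcap\bigl\{\ker\omega(u)\ :\ u:M\to M',\ M'\in D^{<a}(X)\bigr\}.$$
The inclusion $\subset$ holds because derived pullback is right t-exact. For the reverse inclusion, take $u:M\to x_*\omega_x^{<a}(M)$ adjoint to the projection.

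So every natural endomorphism of $\omega$ preserves $\omega_x^{\ge a}$. In particular this subspace is homogeneous for the $y$-grading. Symmetrically, $\omega_y^{\ge b}$ is homogeneous for the $x$-grading. Set
$$\Omega^{a,b}=\frac{\omega_x^{\ge a}\cap\omega_y^{\ge b}}{(\omega_x^{>a}\cap\omega_y^{\ge b})+(\omega_x^{\ge a}\cap\omega_y^{>b})}.$$
By homogeneity this equals $(\omega_x^{\ge a}\cap\omega_y^b)/(\omega_x^{>a}\cap\omega_y^b)$. Summing over $b$ gives $\omega_x^a$, and the other formula is symmetric. Both gradings are multiplicative, so these identifications are too. The parity statement follows from Lemma 1. ∎

We call $b-a$ the *weight* of $\Omega^{a,b}$. Weights add under tensor products. They are unchanged by shifts, because $\Omega(\mathcal O[1])$ is a line of bidegree $(-1,-1)$. Exchanging $X$ and $Y$ negates them. Right t-exactness of pullback gives
$$M\in D^{\le n}(Y)\ \Longrightarrow\ \Omega^{a,b}(M)=0\ \text{ for } b>n.\tag{3}$$

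By Yoneda's lemma, the projector of $\omega_x^0$ onto weight $w$ cuts out a direct summand $K_w$ of $K_x$, with
$$\operatorname{Hom}(M,K_w[-a])=\Omega^{a,a+w}(M)^\vee.\tag{4}$$
We have $K_x=\bigoplus_wK_w$, because the ordinary fibre of a coherent sheaf has only finitely many weights.

Taking $a=-w$ in (4) shows that $K_w[w]$ represents a summand of $(\omega_y^0)^\vee$. It is therefore a summand of $K_y$. Hence

> $K_w$ is a sheaf on $X$, and $K_w[w]$ is a sheaf on $Y$.

## 4. Weights of the conormal space

**Lemma 3.** *All weights of $N=\omega_x^0(\mathcal I)=\mathfrak m/\mathfrak m^2\otimes_\kappa L$ are at most $0$.*

*Proof.* The connecting map identifies the weight $w$ part $N_w$ with $\Omega^{-1,w-1}(\mathcal O_Z)$.

The unit $\mathcal O\to K_x$ factors through a map $\mathcal O_Z\to K_0$. Its pullback under $\rho$ is a nonzero map $\kappa\to\rho^*K_0$ of $\kappa$-vector spaces, hence split injective. So $\Omega(\mathcal O_Z)$ embeds in $\Omega(K_0)$. Since $K_0$ is a sheaf on $Y$, (3) gives $N_w=0$ for $w\ge2$.

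If $\operatorname{char}L\ne2$, then $N_1=0$ by parity and we are done. Suppose that $\operatorname{char}L=2$ and $N_1\ne0$. We derive a contradiction in three steps.

**Step 1: a derivation.** Choose a nonzero functional $\ell:N\to L$ vanishing on all $N_w$ with $w\neq1$. The class of $2$ in $N$ has weight $0$, since it comes from a map $\mathcal O\to\mathcal I$. So $\ell$ kills it. The ring $A/(2,\mathfrak m^2)$ has a coefficient field, so $\ell$ defines a lift $A\to L[\epsilon]/(\epsilon^2)$ of $A\to L$.

The Bockstein operator of this lift is a natural $L$-linear map $\omega_x^a\to\omega_x^{a+1}$ satisfying the Leibniz rule. On $\omega_x^{-1}(\mathcal O_Z)=N$ it equals $\ell$. Let $\partial$ be its component of bidegree $(1,0)$. This is again a natural derivation. It preserves $\omega_y^0$, lowers weights by one, and is nonzero on $\Omega^{-1,0}(\mathcal O_Z)$.

For any $M$, the map $M\to y_*\omega_y^0(M)$ is injective on $\omega_y^0$, and its target is a sheaf on $Y$. Hence $\partial$ is nonzero on the weight $1$ part of the ordinary fibre $y^*M'$ of some sheaf $M'$ on $Y$. Passing to a subsheaf, we may take $M'$ coherent.

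**Step 2: a subgroup of the stabilizer.** By (S4), applied over the dual numbers, the derivations of $y^*|_{\operatorname{Coh}Y}$ form the finite-dimensional space $\operatorname{Lie}\operatorname{Aut}(y)$. The powers $\partial^{2^r}$ are derivations of distinct degrees, so they are eventually zero in this space. Let $\delta=\partial^d$, with $d=2^r\geq1$, be the last nonzero one.

The weight grading and $\delta$ lift $y^*$ to a right exact symmetric monoidal functor $\operatorname{Coh}Y\to\operatorname{Rep}G_{-d}$. By (S4) it comes from a morphism $g:BG_{-d}\to Y$.

The kernel of $G_{-d}\to\operatorname{Aut}(y)$ meets $\alpha_2$ trivially, since $\delta\ne0$. As $G_{-d}/\alpha_2$ is abelian, the kernel is central. It therefore lies in $\mathbb G_m$, which is its own centralizer. Weight $1$ occurs by Step 1, so the kernel is trivial. Thus $g$ is representable, and $Rg_*$ preserves coproducts.

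**Step 3: the contradiction.** Let $P_w$ be the indecomposable two-dimensional representation with weights $w+d$ and $w$. It is a summand of the regular representation, and $\operatorname{Hom}(V,P_w)=V_w^\vee$. So $Rg_*P_w$ is a summand of the sheaf $K_y$, and it represents $(\Omega^{-w,0})^\vee$ on $\operatorname{Coh}Y$. By (4),
$$Rg_*P_w\cong K_w[w].$$

The trivial representation has the resolution
$$\cdots\to P_{-3d}\to P_{-2d}\to P_{-d}\to L\to0.$$
Using its stupid truncations, $Rg_*\mathcal O$ is a sequential homotopy colimit of finite extensions of the objects
$$K_{-(i+1)d}\,[\,i-(i+1)d\,],\qquad i\ge0 .$$
Each lies in $X$-degree $(i+1)d-i\ge1$. Hence $Rg_*\mathcal O\in D^{\ge1}(X)$, which gives $\operatorname{Hom}(\mathcal O,Rg_*\mathcal O)=0$. By adjunction this group is $L$, a contradiction. ∎

## 5. Injective hulls go to shifted injective hulls

The next statement replaces the simple-shifted property of [Yu].

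**Proposition 4.** *Let $J$ be an injective hull of $K_w$ on $X$, and let $J'$ be an injective hull of $K_w[w]$ on $Y$. Then $J\cong J'[-w]$.*

*Proof.* We first show that
$$J/K_w\in D^{\ge w}(Y).\tag{5}$$

Let $E$ be the injective hull of the $A$-module $L$, and let $E^{(n)}$ be the submodule killed by $\mathfrak m^n$. Then $E=\bigcup E^{(n)}$ and $E^{(1)}=L$. The sheaf $\rho_*E$ is injective because $\rho$ is flat. It contains $K_x$, so we may take $J$ to be a summand of it.

The subsheaf of $\rho_*E$ killed by $\mathcal I^n$ is $\rho_*E^{(n)}$. Let $J^{(n)}$ be the corresponding subsheaf of $J$, so that $J=\bigcup J^{(n)}$. We have $J^{(1)}=K_w$, because $J^{(1)}$ is an essential extension of the direct summand $K_w$ inside $K_x$.

The quotient $Q_n=J^{(n+1)}/J^{(n)}$ is a summand of $\rho_*(E^{(n+1)}/E^{(n)})$. It is therefore a retract of a direct sum of copies of the various $K_v$.

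Multiplication embeds $Q_n$ in $\mathcal Hom(\mathcal I^{\otimes n},K_w)$. So a nonzero map $K_v\to Q_n$ gives a nonzero map $K_v\otimes\mathcal I^{\otimes n}\to K_w$. By (4), weight $w$ then occurs in
$$\omega_x^0(K_v)\otimes N^{\otimes n}.$$
The first factor has weights at most $v$, by (3). The second has weights at most $0$, by Lemma 3. Hence $w\le v$.

The retraction onto $Q_n$ therefore kills every copy of $K_v$ with $v<w$. So $Q_n$ is a retract of a sum of copies of $K_v$ with $v\ge w$, and it lies in $D^{\ge w}(Y)$. Taking extensions and a homotopy colimit proves (5).

The obstruction to extending $K_w\to J'[-w]$ over $K_w\to J$ lies in
$$\operatorname{Hom}\bigl((J/K_w)[-1],J'[-w]\bigr)=\operatorname{Hom}\bigl(H_Y^{w-1}(J/K_w),J'\bigr)=0,$$
by (1) and (5). We obtain a map $J\to J'[-w]$ under $K_w$. By symmetry there is also a map $J'[-w]\to J$ under $K_w$.

An endomorphism of an injective hull that fixes its essential subobject is invertible. Both composites are therefore isomorphisms. ∎

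## 6. Proof of Theorem A

### The decomposition

Let $\mathcal J_w$ be the class of injective sheaves $J$ on $X$ such that $J[w]$ is an injective sheaf on $Y$. By (1), this class is closed under products, and $\operatorname{Hom}(\mathcal J_v,\mathcal J_w)=0$ for $v\ne w$.

A nonzero coherent sheaf on $X$ has a nonzero fibre at some matched point. It therefore has a nonzero map to some $K_w$ and, by Proposition 4, to an object of $\mathcal J_w$. Such a map extends to any larger sheaf. It follows that every sheaf on $X$ embeds in a sheaf of the form
$$\prod_wJ_w=\bigoplus_wJ_w,\qquad J_w\in\mathcal J_w.\tag{6}$$
The equality is (2), applied on $Y$. Symmetrically, the classes $\mathcal J_w[w]$ cogenerate $\operatorname{QCoh}Y$.

Define
$$D_w=\{M:\ \operatorname{Hom}(M,J[n])=0\ \text{ for all }n,\text{ all }v\ne w,\text{ and all }J\in\mathcal J_v\}.$$
By (1), membership depends only on the cohomology sheaves, for either t-structure. The sheaves in $D_w$ are closed under subquotients and include $\mathcal J_w$. Also $D_v\cap D_w=0$ for $v\ne w$. For $M\in D_w$, (1) gives
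$$H_X^nM=0\iff\operatorname{Hom}(M,\mathcal J_w[-n])=0\iff H_Y^{n+w}M=0.\tag{7}$$
This proves assertion 3.

Every object of $D^+(X)$ has an injective resolution with terms of the form (6). All maps between such terms are diagonal. Hence $D^+(X)$ has a functorial decomposition $M=\bigoplus M_w$ with $M_w\in D_w$.

For general $M$, split the tower $(\tau_{\ge-n}M)_n$ into its $w$-component and the sum of the other components. By (S2), the homotopy limit $M_w$ of the first tower is a summand of $M$, and $H_X^a(M_w)=(H_X^aM)_w$. Thus $\bigoplus M_w\to M$ is an isomorphism. Orthogonality extends from $D^+(X)$ by writing the target as the homotopy limit of its truncations. This proves assertion 1.

### Compatibility with the tensor product

We have $K_v\in D_v$. So by (4), if $M\in D_w$ then $\Omega(M)$ is pure of weight $w$ at every matched pair. The converse follows from assertion 1 and (S3). Weights add under tensor products, which proves assertion 2.

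By assertion 1 and (7), the functor
$$\Psi:\operatorname{QCoh}X\to\operatorname{QCoh}Y,\qquad \Psi(M)=\bigoplus_wH_Y^w(M)=\bigoplus_wM_w[w],$$
is an equivalence. For sheaves $M\in D_v$ and $M'\in D_w$ on $X$, consider
$$H_Y^v(M)\otimes H_Y^w(M')\longrightarrow H_Y^{v+w}(M\otimes^LM')\longrightarrow H_Y^{v+w}\bigl(H_X^0(M\otimes^LM')\bigr).$$
The first map is the Künneth isomorphism in top degree. The second is an isomorphism by assertion 2 and (7). These maps make $\Psi$ monoidal. It respects the symmetry up to the Koszul sign $(-1)^{vw}$, which the next lemma removes.

**Lemma 5.** *For odd $w$, every sheaf in $D_w$ is killed by $2$.*

*Proof.* Let $M'\in D_w$ be coherent. Then $\Psi M'$ is coherent, since coherent sheaves are the noetherian objects of $\operatorname{QCoh}$. The sheaf $\Psi(\operatorname{Sym}^nM')$ is the sheaf of coinvariants of $(\Psi M')^{\otimes n}$ for the sign-twisted action of $S_n$. If $n$ exceeds the number of local generators of $\Psi M'$, every tensor of generators has a repeated factor. Hence
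$$2\operatorname{Sym}^nM'=0\qquad\text{for } n\gg0.\tag{8}$$

Now let $M\in D_w$ be coherent, and let $x$ be a matched point in its support. Then $K_w\ne0$, so $(\rho_*\kappa)_w\ne0$.

For each $r\geq1$, the map $\rho_*(A/\mathfrak m^r)\to\rho_*\kappa$ is surjective. So some coherent subsheaf $M'$ of $(\rho_*(A/\mathfrak m^r))_w$ has nonzero image in $\rho_*\kappa$. The adjoint map $\rho^*M'\to A/\mathfrak m^r$ is then surjective, and so is $\operatorname{Sym}^n\rho^*M'\to A/\mathfrak m^r$. By (8), $2\in\mathfrak m^r$.

Krull's intersection theorem gives $2=0$ in $A$. Thus $M$ and $2\mathcal O_X$ have disjoint supports, so $2M=0$. Passing to unions finishes the proof. ∎

So $\Psi$ restricts to a symmetric monoidal equivalence $\operatorname{Coh}X\to\operatorname{Coh}Y$. Applying (S4) to it and to its inverse gives $\Psi\cong f^*$ for an isomorphism $f:Y\to X$. This proves assertion 4.

Finally, by (S4), the weight grading of $x^*|_{\operatorname{Coh}X}$ is a cocharacter of $\operatorname{Aut}(x)$. If no stabilizer contains $\mathbb G_m$, it is trivial. Then $K_w=0$ for all $w\ne0$ at every matched pair, and $D(X)=D_0$. ∎

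## 7. Proof of Theorem B

Identify $\operatorname{Perf}(X)=\operatorname{Perf}(Y)$. An *$X$-bundle* is a vector bundle on $X$ placed in degree $0$, and similarly for $Y$. We use two standard observations.

First, a perfect complex whose fibres at closed points lie in even degrees has locally free cohomology sheaves, all in even degrees. If those fibres lie in degree $0$, it is a vector bundle. Both statements follow from semicontinuity and minimal complexes over local rings.

Second, an exact symmetric monoidal functor $\operatorname{Vect}X\to\operatorname{Vect}S$ preserves bounded-above acyclic complexes. By the resolution property it extends uniquely to a right exact symmetric monoidal functor on coherent sheaves. So (S4) applies to it.

**Lemma 6.** *Let $E$ be an $X$-bundle of rank $n$. Let $y$ be a point of $Y$ that is closed or has characteristic $0$. Then $\dim\omega_y(E)=n$. If the characteristic is not $2$, then $\omega_y(E)$ lies in even degrees.*

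*Proof.* Let $W=\omega_y(E)$ have even and odd dimensions $e$ and $o$. For $m>n$, the antisymmetrizer $\sum_{\sigma\in S_m}\operatorname{sgn}(\sigma)\sigma$ vanishes on $E^{\otimes m}$. It therefore vanishes on $W^{\otimes m}$, where $S_m$ acts with Koszul signs.

In characteristic $0$ this forces $o=0$, and the trace of the identity gives $e=n$.

In characteristic $p$, take a tensor containing each even basis vector once and each odd basis vector $p-1$ times. It occurs in its own antisymmetrization with coefficient $((p-1)!)^o\ne0$. Hence
$$e+(p-1)o\le n.\tag{9}$$

For the opposite inequality we use the following result of Coulembier–Ostrik–Tubbenhauer [COT, §2]: *the algebra $\mathbb F_p[S_r]$ contains $b_r$ orthogonal idempotents acting nontrivially on $(\mathbb F_p^n)^{\otimes r}$, where $b_r^{1/r}\to n$.* Here $b_r$ is the number of indecomposable $GL_n$-summands of this tensor power.

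Choose a $Y$-bundle surjecting onto the ideal of the closed point $y$. Let $C$ be its Koszul complex tensored with the cone of $p$. Then $C$ is supported exactly at $y$, and $p\cdot\mathrm{id}_C=0$. So $\mathbb F_p[S_r]$ acts on $E^{\otimes r}\otimes^LC$.

Each of the $b_r$ idempotents acts nontrivially, as one sees at a point of $X$ where $C$ has nonzero fibre. Its image is a nonzero perfect complex supported at $y$, so it has nonzero fibre at $y$. Thus each idempotent acts nontrivially on $W^{\otimes r}$.

This gives $(e+o)^r\ge b_r$ for all $r$, so $e+o\ge n$. Together with (9), this proves the lemma. ∎

**Step 1.** *The sheaves $H_Y^w(E)$ are locally free and their ranks add up to $n$. They vanish for odd $w$, except possibly in case (c) in characteristic $2$.*

In case (a), $\Gamma(\mathcal O_X)=\Gamma(\mathcal O_Y)$. So $Y$ has a point of characteristic $0$ or a closed point of odd characteristic. At that point $e-o=n$. The Euler characteristic is constant on the connected stack $Y$. Since $e+o=n$ at every closed point, $o=0$ at every closed point.

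In case (b), only closed points $y$ of characteristic $2$ need attention. By Lemma 6, $\dim\omega_y$ is additive on short exact sequences of $X$-bundles, so all connecting maps vanish. Since signs are trivial, $\omega_y$ is an exact symmetric monoidal functor $\operatorname{Vect}X\to\operatorname{Vect}B\mathbb G_m$. The resulting map $B\mathbb G_m\to X$ is trivial on stabilizers. So $\omega_y(E)$ lies in degree $0$.

In case (c), every coherent sheaf is locally free, and Lemma 6 suffices.

This step and the following ones also hold with $X$ and $Y$ exchanged.

**Step 2.** *If $V$ is a $Y$-bundle, then so are the objects $V_a=H_X^a(V)[-a]$, and hence all $X$-truncations of $V$.*

At a closed point $y$, Lemma 6 and Step 1 give
$$\sum_a\dim\omega_y(V_a)=\operatorname{rk}V=\dim\omega_y^0(V)\le\sum_a\dim\omega_y^0(V_a).$$
The inequality holds because $V$ is an iterated extension of the $V_a$. So every $\omega_y(V_a)$ lies in degree $0$.

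**Step 3.** *Each $H_X^a$ is exact on short exact sequences of $Y$-bundles.*

Counting dimensions with Lemma 6 shows that each $\omega_x^a$ is exact on such sequences at closed points $x$. By Step 1, $\omega_x^a(V)=x^*H_X^a(V)$. Nakayama's lemma shows that each $H_X^a$ preserves surjections of $Y$-bundles. So the long exact sequence breaks into short ones.

**Step 4.** *If $U\in D^{\le a}(X)$ and $U'\in D^{>a}(X)$ are $Y$-bundles, then $\operatorname{Hom}(U,U'[k])=0$ for all $k$.*

This is clear for $k\le0$. For $k\ge1$ we argue by induction. By (S2) and the resolution property, a given class vanishes after pullback along some surjection of $Y$-bundles $V\to U$. Let $V'$ be the kernel. By Step 3, $X$-truncation gives a triangle
$$\tau_{\le a}V'\to\tau_{\le a}V\to U.$$
So the class comes from $\operatorname{Hom}(\tau_{\le a}V',U'[k-1])$. This group vanishes by Step 2 and induction.

**Conclusion.** Let $\mathcal V_w$ consist of the $X$-bundles $E$ for which $E[w]$ is a $Y$-bundle. Step 4 gives $\operatorname{Hom}(\mathcal V_v,\mathcal V_w[k])=0$ for $v>w$ and all $k$. Its counterpart gives the same for $v<w$.

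The Postnikov towers in Step 2 therefore split, and
$$\operatorname{Vect}X=\bigoplus_w\mathcal V_w,\qquad\operatorname{Vect}Y=\bigoplus_w\mathcal V_w[w].$$
So $E\mapsto\bigoplus_wH_Y^w(E)$ is an equivalence. It and its inverse are exact by Step 3. It is monoidal by the Künneth formula. It is symmetric because, by Step 1, either all degrees are even or $2=0$. By (S4), $X\cong Y$. ∎

## 8. Proof of Theorem C

The functor is the classical Bernstein–Gelfand–Gelfand correspondence [BGG]. In general its source is naturally a category of representations of a supergroup. In characteristic $2$ that supergroup is the ordinary group scheme $G_1=\alpha_2\rtimes\mathbb G_m$.

Let $k$ have characteristic $2$. The category $\operatorname{Perf}([\mathbb A^1/\mathbb G_m])$ is the bounded homotopy category of finite graded free $k[t]$-modules, with $\deg t=1$. Write $\mathcal O(j)=k[t](j)$.

An object of $\operatorname{Perf}(BG_1)$ is represented by a finite-dimensional bigraded space $(V_j^i)$ with commuting square-zero operators $d$ and $\partial$, which raise $i$ and $j$ respectively. Define
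$$\Phi(V)^n=\bigoplus_{i+j=n}V_j^i\otimes\mathcal O(j),\qquad\text{with differential } d+t\partial.$$
Since all signs are trivial, this is a symmetric monoidal functor on complexes that commutes with shifts and cones. Filtering by $j$ shows that it takes $d$-acyclic complexes to acyclic complexes. So it induces an exact tensor functor on derived categories.

The simple representation $k_j$ of weight $j$ goes to $\mathcal O(j)[-j]$. The projective cover of $k_i$ has kernel $k_{i+1}$. Hence $\operatorname{Ext}^m(k_i,k_j)$ vanishes unless $m=j-i\ge0$. In that case it is one-dimensional, spanned by the product of the successive extension classes.

The group $\operatorname{Hom}(\mathcal O(i)[-i],\mathcal O(j)[m-j])$ is nonzero under exactly the same condition, and is then spanned by $t^m$. The functor $\Phi$ sends each of the extension classes to $t$. It is therefore fully faithful on the objects $k_j$ and their shifts.

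These objects generate the source as a triangulated category, and their images generate the target. So $\Phi$ is a tt-equivalence. The stacks are not isomorphic, since $BG_1$ has one point and $[\mathbb A^1/\mathbb G_m]$ has two. ∎

By Theorem A, this equivalence does not extend to a tt-equivalence of the unbounded derived categories.

## References

- [Bal] P. Balmer, *The spectrum of prime ideals in tensor triangulated categories*, J. reine angew. Math. 588 (2005).
- [BGG] I. Bernstein, I. Gelfand, S. Gelfand, *Algebraic bundles over $\mathbb P^n$ and problems of linear algebra*, Funct. Anal. Appl. 12 (1978).
- [Bh] B. Bhatt, *Algebraization and Tannaka duality*, arXiv:1404.7483.
- [BHL] B. Bhatt, D. Halpern-Leistner, *Tannaka duality revisited*, arXiv:1507.01925.
- [COT] K. Coulembier, V. Ostrik, D. Tubbenhauer, *Growth rates of the number of indecomposable summands in tensor powers*, arXiv:2301.00885.
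- [FI] H. Fukuyama, I. Iwanari, *Monoidal infinity category of complexes from Tannakian viewpoint*, arXiv:1004.3087.
- [Ha] J. Hall, *The Balmer spectrum of a tame stack*, arXiv:1411.6295.
- [HNR] J. Hall, A. Neeman, D. Rydh, *One positive and two negative results for derived categories of algebraic stacks*, arXiv:1405.1888.
- [HR1] J. Hall, D. Rydh, *Perfect complexes on algebraic stacks*, Compos. Math. 153 (2017).
- [HR2] J. Hall, D. Rydh, *Coherent Tannaka duality and algebraicity of Hom-stacks*, arXiv:1405.7680.
- [IO] D. Ito, N. Olander, *Bondal–Orlov reconstruction for tame stacks with trivial generic stabilizer*, arXiv:2609.28867.
- [Iw] I. Iwanari, *Tannaka duality and stable infinity-categories*, arXiv:1409.3321.
- [Lu] J. Lurie, *Tannaka duality for geometric stacks*, arXiv:math/0412266.
- [Ne] A. Neeman, *The chromatic tower for $D(R)$*, Topology 31 (1992).
- [St] G. Stefanich, *Tannaka duality and 1-affineness*, arXiv:2311.04515.
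- [Ta] S. Tan, *Derived reconstruction of semisimple tensor and module categories*, arXiv:2609.06753.
- [Yu] J. Yu, *Simple-shifted monoidal derived equivalences for tensor categories*, arXiv:2610.26196.
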